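\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Exact Elimination of Small Scales at a Size-Independent Resolution in the Nikolaevskii Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the fine levels of a band-limited wavelet decomposition of the Nikolaevskii model can be eliminated without any loss of dynamical information, at a resolution independent of the system size $L$. On the attractor the eliminated levels are a Lipschitz function of the exponentially weighted past of the retained ones. The retained levels have exactly the entropy of the full system. They also have exactly its Lyapunov exponents, down to a negative threshold proportional to the sixth power of the cutoff wavenumber. In particular the number of determining modes is of order $L$, which is optimal. The proof covers the Kuramoto-Sivashinsky equation as well. Its main tool is a self-consistent weight which moves resolution from quiet regions to those where a perturbation is concentrated.
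\end{abstract}

\section{Introduction}

The picture of extensive chaos suggests that a large system can be described by a fixed number of variables per unit length. Numerical support for this has come from the wavelet study of the Kuramoto-Sivashinsky (KS) equation by Wittenberg and Holmes \cite{WH} and from covariant Lyapunov vectors \cite{Yang}. For the Nikolaevskii model, whose chaos is also observed to be extensive \cite{XTGT}, Xiong, Gunton, Xi and Toral \cite{XGXT} found that the finest Daubechies level could be removed with little effect on the Lyapunov spectrum. Their result is numerical and approximate, and concerns one system size ($L\approx158$) at one value of the control parameter. It leaves open whether any fixed resolution remains sufficient as $L\to\infty$.

The rigorous form of this question concerns determining modes \cite{FP}: low modes whose asymptotic agreement forces two solutions to converge to each other. For the KS equation their number is finite \cite{NST}, but the classical estimates, like those for inertial manifolds \cite{JRT}, grow faster than $L$. Four suitably placed point values are also determining \cite{FK}, though these involve all wavenumbers. Much is now known about the size of KS solutions. Space-time averages of derivatives are bounded by powers of $\log L$ \cite{Otto,GJO}, the $L^2(0,L)$ norm is eventually $O(L^{5/6})$ \cite{IKX}, and finite-energy solutions on the line grow at most polylogarithmically \cite{LKQZ}. To our knowledge, no bound linear in $L$ on the number of determining modes has been obtained for either equation.

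The difficulty is intermittency. A perturbation can concentrate where the field is largest, so the usual energy argument requires the cutoff to resolve the most violent structure anywhere in the system. (For the analogous problem in fluids see \cite{CD}.) Even optimal bounds on averages do not make that argument uniform in $L$.

In this paper we show that averages nevertheless suffice. A function without wavenumbers below $K$ behaves, in a suitable weighted norm, as though it had a position-dependent cutoff whose \emph{mean} is $K$. We let the perturbation choose its own weight, so that this local cutoff is high wherever the perturbation is concentrated. The outcome is an exact counterpart of the observation in \cite{XGXT}, valid for every value of the control parameter, every size and every trajectory.

Section 2 describes the model and the decomposition. Section 3 states the theorem, proves it in three steps, and derives the consequences for the Lyapunov spectrum and the number of levels. Section 4 discusses what remains open.

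\section{Model and Band-Limited Wavelet Decomposition}

We consider real $L$-periodic solutions with zero mean, $L\ge1$, of
\begin{equation}\label{model}
v_t+vv_x=\LL v,\qquad \LL e^{iqx}=\sigma(q)e^{iqx},\qquad
\sigma(q)=-q^{2n}+\sum_{j=1}^{n-1}\sigma_jq^{2j},
\end{equation}
with $n\ge2$ and real $\sigma_j$. The Nikolaevskii model has $n=3$ and $\sigma=q^2[\epsilon-(1-q^2)^2]$. The KS equation has $n=2$ and $\sigma=q^2-q^4$.

We write $\av f=L^{-1}\int_0^Lf\,dx$ and $\|f\|^2=\av{f^2}$. Positive constants $c,C$ depend only on $\sigma$ and on indicated exponents, and \emph{never on $L$ or on the cutoff $K$}. Constants called $A$ may depend on $L$ and $K$.

Equation (\ref{model}) has a compact global attractor of smooth functions (see \cite{Good,Witt}). We recall Goodman's argument, which applies to any $n$. Choose $b>0$ with $\av{u\LL u}\le-\|u_x\|^2+b\|u\|^2$. Take a narrow periodic bump $\zeta\ge0$ of mean one, and a mean-zero $\chi$ with $\chi'=2(b+1)(1-\zeta)$. Put $u=v-\chi$, and translate $\zeta$ and $\chi$ with velocity $\av{\zeta u}/2$. Then
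\[
\tfrac12\tfrac d{dt}\|u\|^2\le-\|u_x\|^2-\|u\|^2+(b+1)\big(\av{\zeta u^2}-\av{\zeta u}^2\big)+A\|u\|.
\]
For a narrow enough bump the first term absorbs the third. This gives an absorbing ball, and parabolic smoothing gives the attractor.

We expand $v=\sum a_{jk}(t)\Psi_{jk}(x)$ in the periodic Meyer basis \cite{Daub}, orthonormal for $\av\cdot$. As in \cite{XGXT}, the levels $j\le J$ contain $N=2^{J+1}$ coefficients, so their resolution is $\ell=L/N$. Let $P_J$ be the projection onto these levels, and let $P$ be the projection onto the Fourier modes with $|q|<K$. The Meyer levels $j\le J$ contain all modes with $|q|\le2\pi/(3\ell)$. Hence
\begin{equation}\label{meyer}
\|Pw\|\le\|P_Jw\|\qquad\text{for } K=2\pi/(3\ell).
\end{equation}
This is the only property of the basis that we use. The Shannon basis has it too.

For two solutions $v_1,v_2$ put $V=(v_1+v_2)/2$ and consider
\begin{equation}\label{lin}
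w_t=\LL w-(Vw)_x .
\end{equation}
The difference $v_1-v_2$ solves (\ref{lin}). When $v_1=v_2$, (\ref{lin}) is the tangent equation that defines the Lyapunov spectrum.

\section{Wavelet Analysis: Results and Proofs}

\begin{theorem}
There are $K_0$ and $c_0>0$, depending only on $\sigma$, with the following property. Let $L\ge1$, $K\ge K_0$ and $\gamma=c_0K^{2n}$, and let $v_1,v_2$ be trajectories on the attractor. Then every solution of (\ref{lin}) on $t\ge t_0$ satisfies
\begin{equation}\label{main}
\|w(t)\|^2\le Ae^{-2\gamma(t-t_0)}\|w(t_0)\|^2+A\int_{t_0}^te^{-2\gamma(t-t')}\|Pw(t')\|^2dt',
\end{equation}
with $A=A(\sigma,L,K)$. For arbitrary solutions $v_1,v_2$ starting at time $0$, the same holds for $t_0\ge1$, with $A$ depending also on their initial data.
\end{theorem}

By (\ref{meyer}), $P$ may be replaced by $P_J$ as soon as $\ell\le\ell_0=2\pi/(3K_0)$.

\subsection{Distribution of the Local Energy}

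Apart from smoothness at fixed $L$, the following bound is all that we need from the nonlinear equation.

\begin{proposition}\label{mom}
For each $p\ge1$ and $t_1\le t_2$, trajectories on the attractor satisfy
\[
\int_{t_1}^{t_2}\av{|v|^p}\,dt\le C_p(t_2-t_1)+A_p.
\]
\end{proposition}

This estimate is auxiliary, and we include a proof because we know of no published statement to quote. The idea that the energy inequality alone forces entropy-like behavior at large scales comes from \cite{DOW,GO}. Comparison of KS solutions with the Hopf-Lax formula is used in \cite{LKQZ}.

Introduce a height $h$ with $h_x=v$ and $h_t+\frac12h_x^2=\LL h-C_0$. With $\omega=\pi^{-1}\operatorname{sech}x$, define the smoothed height and the local energy by
\[
H=\omega*h,\qquad E=\omega*v^2 .
\]
We have $|\omega'|\le\omega$, and the higher derivatives and the tail integrals of $\omega$ are bounded by $C\omega$. Hence $|E_x|\le E$ and $|h-H|\le CE^{1/2}$. Since derivatives of $\omega$ have zero integral, also $|\LL H|\le C(E-H_x^2)^{1/2}$. We can therefore fix $C_0$ so that
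\begin{equation}\label{sub}
H_t\le-\tfrac14E-\tfrac14H_x^2\le-\tfrac12H_x^2 .
\end{equation}
Let $T_rf(x)=\min_y[f(y)+(x-y)^2/(2r)]$ be the Hopf-Lax semigroup. Integrating (\ref{sub}) along straight lines shows that
\begin{equation}\label{mono}
r\mapsto T_rH(t-r)\ \text{ is nondecreasing and is at least } H(t).
\end{equation}
These facts and the next lemma hold in every Galilean frame.

\begin{lemma}\label{reg}
Let $\alpha=(4n-1)/(4n-3)$ and $0<r\le1$. Then $|v(x,t)|\le CB^\alpha$, where $B=r^{-1}\big(1+\int_{t-r}^tE(x,t')dt'\big)$.
\end{lemma}

\begin{proof}
Take a smooth cutoff $0\le\zeta\le1$, equal to $1$ within distance $1$ of a point $x'$ and supported within distance $2$. Put $f=\zeta^nv$, $I=\int f^2$ and $D=\int(\partial_x^nf)^2$. The local energy inequality, with $E=E(x',\cdot)$, is
\[
\dot I\le-D+CE+C\int\zeta^{2n-1}|v|^3 .
\]
The Agmon and H\"older inequalities give $\sup|f|\le CI^{\frac12-\frac1{4n}}D^{\frac1{4n}}$ and $\int\zeta^{n-1}v^2\le CI^{\frac1{4n}}E^{1-\frac1{4n}}$. By Young's inequality, $\dot I\le C(1+I)^{2n/(4n-1)}E$. With $\mu=(4n-1)/(2n-1)<3$, this reads $\frac d{dt}(1+I)^{1/\mu}\le CE$.

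Start from a time in $[t-r,t-r/2]$ at which $E(x,\cdot)\le2B$, and use $E(x',\cdot)\le e^{|x-x'|}E(x,\cdot)$. We obtain $I\le CB^\mu e^{3|x-x'|}$ on $[t-r/2,t]$.

For $\tau\le1$ and $j=0,1$, the $j$th derivative of the kernel of $e^{\tau\LL}$ is at most $C\tau^{-(j+1)/(2n)}\exp(-4|x|\tau^{-1/(2n)})$, by a shift of the Fourier contour. Duhamel's formula over a time $\tau\le r/2$ therefore gives
\[
|v(x,t)|\le C\tau^{-1/(4n)}B^{\mu/2}+C\tau^{1-1/n}B^\mu .
\]
Take $\tau=\frac12B^{-2n\mu/(4n-3)}$, which is at most $r/2$ because $B\ge1/r$.
\end{proof}

\begin{lemma}\label{HL}
On the attractor, $T_2H(t-2)\le T_1H(t-1)+C$.
\end{lemma}

\begin{proof}
Since $(2n-2)\alpha<2n-1$, we can fix $0<\delta<1/10$ with
\begin{equation}\label{delta}
(2n-2)(1+5\delta)\alpha<(2n-1)(1-2\delta).
\end{equation}
For $0<r\le1$ let
\[
d(x,t,r)=[T_2H(t-2)-T_rh(t-r)](x),\qquad M_*=\sup_{x,t,r}r^{1/\delta}d .
\]
The supremum is finite on a complete bounded trajectory. Averaging $h(y)+(x-y)^2/2$ against translates of $\omega$ gives $T_1H\ge T_1h-C$. It thus suffices to prove $M_*\le C$.

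Suppose that $M_*$ is large. Choose $(x,t,r)$ with $r^{1/\delta}d\ge M_*/2$, and call this value of $d$ $M$. Then $M$ is large and $1/r\le M^\delta$. Moreover $d(\cdot,\cdot,r')\le2M$ for $r\le r'\le1$, and $d(\cdot,\cdot,r/2)\le CM$. The quantity $d$ is Galilean invariant. We may thus assume that $(x,t)=(0,0)$, that the minimum in $T_rh(-r)(0)$ is attained at $0$, and that $h(0,-r)=0$. Then $T_2H(-2)(0)=M$.

\emph{Step 1: bounds near the origin.} We have
\begin{equation}\label{low}
H\ge M-\frac{x^2}{2|t|}\quad(t\le-2),\qquad h\ge-M-\frac{x^2}{2|t|}\quad(t\le-r).
\end{equation}
The first bound is (\ref{mono}). For $t\ge-1$ the second is $d(0,0,|t|)\le2M$. For $t<-1$, apply $T_{|t|-1}$ to $T_1h(t)\ge T_2H(t-1)-2M$ and use the first.

The bound $d(0,-r/2,r/2)\le CM$ supplies a point $y$ with $H(y,-2-r/2)+y^2/4\le CM$. Comparison with (\ref{low}) gives $y^2\le CM/r$. By (\ref{mono}), $H(x,-2-3r/8)\le C(M+x^2)/r^2$. Now (\ref{sub}), (\ref{low}) and Lemma \ref{reg} give
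\begin{equation}\label{poly}
\int_{-2-3r/8}^{-r}E\,dt\le C\frac{M+x^2}{r^2},\qquad
|v|\le C\Big(\frac{M+x^2}{r^3}\Big)^\alpha\quad\big(-2-\tfrac r4\le t\le-r\big).
\end{equation}
Integrate the first bound against $(M+x^2)^{-2}$. This yields a time $t_*\in[-2-r/4,-2]$ with $\int E(M+x^2)^{-2}dx\le Cr^{-3}M^{-1/2}$. As $|E_x|\le E$ and $\delta<1/10$, at this time
\[
|h-H|\le Cr^{-3/2}M^{-1/4}(M+x^2)\le r(M+x^2)/50 .
\]
Put $g=h+x^2/(2|t|-r)$ for $t_*\le t\le-r$. Then $g_x$ obeys the bound for $v$ in (\ref{poly}), and
\begin{equation}\label{g}
g\ge-M+\frac{rx^2}{25},\qquad g(x,t_*)\ge\frac M2+\frac{rx^2}{50},\qquad g(0,-r)=0 .
\end{equation}
We show that the minimum of $g$ cannot fall this fast.

\emph{Step 2: a weighted energy.} The equation for $g$ is $g_t+bg_x+\frac12g_x^2=\LL g+b_0(t)$, where $b=2x/(2t+r)$ and $|b_x|+|b_0|\le C/r$. Set
\[
\beta=M^{2\delta-1},\qquad \phi=\beta g,\qquad \phi_j=\partial_x^j\phi,\qquad Y=\int_{\mathbb R}e^{-\phi}(\beta+\phi_1^2)\,dx .
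\]
Using $3\int e^{-\phi}\phi_1^2\phi_2=\int e^{-\phi}\phi_1^4$, we find
\begin{equation}\label{Y}
\dot Y\le\frac CrY-\frac1{6\beta}\int e^{-\phi}\phi_1^4+\int e^{-\phi}\big[2\phi_1\LL\phi_1-(\beta+\phi_1^2)\LL\phi\big].
\end{equation}
For $1\le j\le n+1$ let $B_j=\int e^{-\phi}(\phi_j^2+|\phi_j|^{(2n+2)/j})$. After integration by parts, the last integral in (\ref{Y}) equals $-B_{n+1}$ plus bounded multiples of terms $\int e^{-\phi}\prod_i\phi_{j_i}$. Each product has at least two factors, has $\sum j_i\le2n+2$ and $j_i\le n+1$, and contains $\phi_{n+1}$ at most once. We can choose $p_i\in[2,(2n+2)/j_i]$ with $\sum1/p_i=1$. Young's inequality then bounds each term by $\eta B_{n+1}+C_\eta\sum_{j\le n}B_j$, for any $\eta>0$.

For $2\le j\le n$ and $p\in\{2,(2n+2)/j\}$, one more integration by parts gives
\[
\int e^{-\phi}|\phi_j|^p\le C\int e^{-\phi}|\phi_j|^{p-2}|\phi_{j-1}|\big(|\phi_{j+1}|+|\phi_1\phi_j|\big).
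\]
By Young's inequality, $B_j\le\eta B_{j+1}+C_\eta(B_{j-1}+B_1)$, and by induction $B_j\le\eta B_{n+1}+C_\eta B_1$. The last integral in (\ref{Y}) is therefore at most $CB_1$, and
\[
\dot Y\le\frac CrY+\int e^{-\phi}\phi_1^4\Big(C\phi_1^{2n-2}-\frac1{6\beta}\Big).
\]

\emph{Step 3: contradiction.} Where $x^2\le M^{1+2\delta}$ we have $|g_x|\le CM^{(1+5\delta)\alpha}$, so the last bracket is negative by (\ref{delta}). Elsewhere $g\ge M+rx^2/50$, and that region contributes at most $M^Ce^{-\beta M}$. Also $Y(t_*)\le M^Ce^{-\beta M/2}$ by (\ref{g}). Hence
\[
Y(-r)\le M^C\exp\big(CM^\delta-\tfrac12M^{2\delta}\big).
\]
But $g(0,-r)=0$ and the bound on $g_x$ give $Y(-r)\ge M^{-C}$. This is impossible for large $M$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mom}]
By Lemma \ref{HL}, the semigroup property and (\ref{mono}), $T_rH(t-r)$ varies by at most $C$ over $1\le r\le3$. For a large enough $C_1$, the minimum in
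\[
S(x,t)=\min_{1\le r\le3}\big[T_rH(t-r)(x)+C_1(r-2)^2\big]
\]
is therefore attained in the interior. Freeze the minimizing point $(y,t-r)$. We see that the Lipschitz function $S$ is touched from above at every point by a smooth $\psi$ with $|\psi_t+\frac12\psi_x^2|\le2C_1$. So $S$ satisfies this inequality almost everywhere. For $U>0$ the same holds for
\[
S_U(x,t)=\min_{\xi\ge0}[S(x-\xi,t)+U\xi],
\]
which is a minimum of translates of $S$.

We now follow the rising-sun proof of the John-Nirenberg inequality. The sets $\Omega_U=\{S_U<S\}$ decrease with $U$ and are empty for $U>A$. Outside $\Omega_U$ we have $S_x\le U$. Inside, $\partial_xS_U=U$, so at fixed time $S_x$ has mean $U$ on each component. The function $z=S-S_U$ satisfies, almost everywhere,
\[
z_t+Uz_x+\tfrac12(S_x-U)^21_{\Omega_U}\le4C_11_{\Omega_U}.
\]
Jensen's inequality on the components of $\Omega_{U+a}$ gives $\av{(S_x-U)^21_{\Omega_U}}\ge a^2\av{1_{\Omega_{U+a}}}$. With $a=4C_1^{1/2}$, integration yields
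\[
\int_{t_1}^{t_2}\av{1_{\Omega_{U+a}}}\,dt\le\frac12\int_{t_1}^{t_2}\av{1_{\Omega_U}}\,dt+A .
\]
Iterate this, and repeat the argument with $x$ reflected. We obtain $\int_{t_1}^{t_2}\av{|S_x|^p}dt\le C_p(t_2-t_1)+A_p$ for every $p$. Finally, $S(x,t+2)\le H(x,t)\le S(x,t)$, so (\ref{sub}) gives
\[
\frac14\int_{t-1}^tE\,dt'\le S(x,t-1)-S(x,t+2)\le\int_{t-1}^{t+2}\big(\tfrac12S_x^2+2C_1\big)dt' .
\]
Lemma \ref{reg} with $r=1$ completes the proof.
\end{proof}

Proposition \ref{mom} extends to any solution for $t_1\ge1$, with $C_p+2$ in place of $C_p$ and with $A_p$ depending on the data. Indeed, fix a window length $T\ge A_p$. By attraction and continuous dependence, the integral over every sufficiently late window is at most $(C_p+2)T$.

\subsection{Redistribution of the Spectral Gap}

We now come to the main part of the argument. Let $\Lambda=|\partial_x|$. The next lemma says that the weight $e^{-\varphi}$ turns the cutoff $K$ into the local cutoff $K+\Lambda\varphi$. Multiplying by an outer function is a classical device in the theory of spectral gaps \cite{HJ}.

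\begin{lemma}\label{gap}
Let $w$ and $\varphi$ be real, smooth and periodic, with $Pw=0$ and $k=K+\Lambda\varphi>0$. Then $f=e^{-\varphi}w$ satisfies $\av{kf^2}\le\av{f_x^2/k}$.
\end{lemma}

\begin{proof}
Let a tilde denote the conjugate function, so that $\tilde\varphi_x=\Lambda\varphi$. The function $w+i\tilde w$ contains only wavenumbers $q\ge K$, and $e^{-\varphi-i\tilde\varphi}$ contains only $q\ge0$. Their product $F$ therefore satisfies $\operatorname{Im}\av{\bar FF_x}\ge K\av{|F|^2}$. Write $F=e^{-i\tilde\varphi}(f+ig)$ with $g=e^{-\varphi}\tilde w$. The inequality becomes
\[
\av{k(f^2+g^2)}\le-2\av{gf_x}\le\av{kg^2}+\av{f_x^2/k}.\qedhere
\]
\end{proof}

A weight also has a cost, of order $\varphi_x^{2n}$, in the energy estimate. We need weights for which $\Lambda\varphi$ can be large while $\varphi_x$ is comparatively small where the perturbation lives.

Let $\Pi_y=e^{-y\Lambda}$ be convolution with the Poisson kernel $p_y(x)=y/[\pi(x^2+y^2)]$. Fix $0<s\le1/(2n)$, to be chosen later, and take $K\ge1$. For a nonnegative periodic measure $\rho$ of mean one, put $R(x,y)=\Pi_{1+y}\rho(x)$ and $R_0=R(\cdot,0)$. Define
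\[
\mathcal F[\rho]=\frac{2K}{1+s}\int_0^\infty\big(\av{R^{1+s}}-1\big)dy,\qquad
\Phi=\int_0^\infty\Pi_y\big(R(\cdot,y)^s-1\big)dy,
\]
\begin{equation}\label{weight}
\varphi_\rho=K\Pi_1\Phi+\text{const},\qquad \kappa=K(1+R_0^s).
\end{equation}
The constant is fixed by $2\av{\rho\varphi_\rho}=\mathcal F[\rho]$. The integrals converge exponentially, uniformly in $\rho$. Hence $\varphi_\rho$ is smooth, is bounded by $A$, and depends continuously on $\rho$ in the weak-$*$ topology.

\begin{lemma}\label{wts}
With constants independent of $\rho$ and $s$, the function $\varphi=\varphi_\rho$ satisfies
\begin{gather}
K+\Lambda\varphi\ge c\kappa,\label{wa}\\
|\partial_x^j\varphi|\le C_j\kappa\ \ (j\ge2),\qquad |\kappa_x|\le\kappa,\qquad |\Lambda\log\kappa|\le C,\label{wb}\\
K^{2n}\av{R_0^{1+2ns}}\le2\av{\rho\kappa^{2n}},\label{wc}\\
\av{\rho\varphi_x^{2n}}\le Cs^n\av{\rho\kappa^{2n}}.\label{wd}
\end{gather}
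\end{lemma}

\begin{proof}
We use the elementary bounds $|p_1'|\le p_1$, $|\partial_x^jp_y|\le C_jy^{-j}p_y$, and $p_y\le yp_1$ for $y\ge1$. Put $G=R^s$.

By Jensen's inequality $G(\cdot,y+a)\ge\Pi_aG(\cdot,y)$, so $G_y\ge-\Lambda G$. Therefore $\frac d{dy}\Pi_yG\ge-2\Pi_y\Lambda G$. Integration over $y$ gives $\Lambda\Phi\ge(R_0^s-1)/2$, so that
\[
K+\Lambda\varphi\ge\tfrac K2(1+\Pi_1R_0^s).
\]
Since $|\partial_x\log R_0|\le1$, we have $\Pi_1R_0^s\ge cR_0^s$. This proves (\ref{wa}).

Next, $\Pi_{1+y}G\le(\Pi_{2+2y}\rho)^s\le(2+2y)^sR_0^s$. For $j\ge2$ it follows that
\[
|\partial_x^j\varphi|\le C_jKR_0^s\int_0^\infty(1+y)^{s-j}dy\le C_j\kappa .
\]
The kernel bounds give $|\kappa_x|\le\kappa$ and $|(\log\kappa)_{xx}|\le C$. Also $R_0(x+\xi)\le2(1+\xi^2)R_0(x)$, so the increments of $\log\kappa$ grow at most logarithmically. The formula $\Lambda a=\frac1{2\pi}\int[2a(x)-a(x+\xi)-a(x-\xi)]\xi^{-2}d\xi$ now completes (\ref{wb}).

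Inequality (\ref{wc}) follows from $\av{R_0^{1+2ns}}=\av{\rho\,\Pi_1R_0^{2ns}}\le\av{\rho(2R_0)^{2ns}}$.

For (\ref{wd}) we use a martingale representation of Gundy-Varopoulos type \cite{GV}. Run a planar Brownian motion $(x_t,y_t)$ from height $y_0$, with $x_0$ uniform over a period, until it reaches $y=0$. Let
\[
\Xi_t=\int_0^t(G_y\,dx-G_x\,dy).
\]
This martingale is orthogonal to the bounded martingale $R(x_t,y_t)$, and $d[\Xi]=s^2R^{2s-2}d[R]$. As $R$ is bounded away from zero, $\sup|\Xi|$ has all moments. Put
\[
X=\mathbb E\int\Xi^{2n-2}R^{2s-1}d[R].
\]
It\^o's formula gives, for the values at the exit time,
\[
\mathbb E[R\,\Xi^{2n}]=n(2n-1)s^2X,\qquad \mathbb E[R^{1+2s}\Xi^{2n-2}]\ge s(1+2s)X .
\]
Thus $\mathbb E[R\,\Xi^{2n}]\le Cs\,\mathbb E[R^{1+2s}\Xi^{2n-2}]$. The exit point is uniform, so H\"older's inequality yields
\begin{equation}\label{mart}
\mathbb E[R\,\Xi^{2n}]\le Cs^n\av{R_0^{1+2ns}} .
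\end{equation}
Let $\zeta(x,y)$ be the bounded harmonic extension of $R_0\Phi_x^{2n-1}$. The occupation density of $y_t$ is $2\min(y,y_0)$, and $\av{\zeta_xG_y-\zeta_yG_x}=-\frac d{dy}\av{\zeta G_x}$. Consequently
\[
\mathbb E[\zeta\,\Xi]=2\int_0^{y_0}\av{\zeta G_x}dy\ \longrightarrow\ 2\av{R_0\Phi_x^{2n}}\qquad(y_0\to\infty).
\]
The left side is at most $\mathbb E[R\,\Xi^{2n}]^{1/(2n)}\av{R_0\Phi_x^{2n}}^{1-1/(2n)}$. By (\ref{mart}), $\av{R_0\Phi_x^{2n}}\le Cs^n\av{R_0^{1+2ns}}$. Finally, Jensen's inequality gives $\av{\rho\varphi_x^{2n}}\le K^{2n}\av{R_0\Phi_x^{2n}}$, and (\ref{wc}) gives (\ref{wd}).
\end{proof}

The small factor in (\ref{wd}) appears only in averages against $\rho$. We therefore need $\rho$ to be the weighted density of the perturbation itself. Define
\[
\NN[w]=\inf_\rho\av{e^{-2\varphi_\rho}w^2},\qquad\text{so that}\qquad A^{-1}\|w\|^2\le\NN[w]\le A\|w\|^2 .
\]

\begin{lemma}\label{self}
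For smooth $w\ne0$, the infimum is attained at a measure satisfying $\rho=e^{-2\varphi_\rho}w^2/\NN[w]$.
\end{lemma}

\begin{proof}
By the Schauder-Tychonoff theorem, the map $\rho\mapsto e^{-2\varphi_\rho}w^2/\av{e^{-2\varphi_\rho}w^2}$ has a fixed point $\rho$. The functional $\mathcal F$ is convex, and its derivative at any $\rho'$ is $2\varphi_{\rho'}$. With our normalization this gives $2\av{\rho\varphi_{\rho'}}\le\mathcal F[\rho]=2\av{\rho\varphi_\rho}$. By Jensen's inequality,
\[
\av{e^{-2\varphi_{\rho'}}w^2}=\av{e^{-2\varphi_\rho}w^2}\,\av{\rho\,e^{2\varphi_\rho-2\varphi_{\rho'}}}\ge\av{e^{-2\varphi_\rho}w^2}.\qedhere
\]
\end{proof}

\subsection{Temporal Behavior of the Fine Levels}

When it is measured by $\NN$, the growth rate of a fine-scale perturbation depends on a spatial \emph{mean} of the field.

\begin{proposition}\label{coer}
There are $s$, $p$, $c_1>0$ and $K_1$, depending only on $\sigma$, with the following property. Let $K\ge K_1$, let $V$ and $w\neq0$ be smooth with $Pw=0$, and let $\varphi$ be the weight of Lemma \ref{self}. Then
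\[
\av{e^{-2\varphi}w\,[\LL w-(Vw)_x]}\le\big(-c_1K^{2n}+C\av{|V|^p}\big)\NN[w].
\]
\end{proposition}

\begin{proof}
Put $f=e^{-\varphi}w$, so that $f^2=\NN\rho$, and let $D_j=\|\kappa^{n-j}\partial_x^jf\|^2$. Until $s$ is fixed, all constants are independent of it.

\emph{Dissipation.} Apply Lemma \ref{gap} with $\varphi-(n-\frac12)\log\kappa$ in place of $\varphi$. By (\ref{wa}) and (\ref{wb}), its local cutoff is at least $c\kappa$ for large $K$. We get $D_0\le CD_1+CK^{-2}D_0$, hence $D_0\le CD_1$. Integration by parts gives
\[
D_j\le D_{j-1}^{1/2}\big(D_{j+1}^{1/2}+CK^{-1}D_j^{1/2}\big),\qquad 1\le j<n .
\]
For large $K$, induction yields $D_j\le CD_{j+1}$. Thus
\begin{equation}\label{diss}
K^{2n}\NN\le D_0\le CD_n .
\end{equation}

\emph{Cost of the weight.} Let $\theta=(\varphi_x^2+\kappa)^{1/2}\ge1$ and $F_j=\|\theta^{n-j}\partial_x^jf\|$. By (\ref{wb}), $|\theta_x|\le C\theta^2$ and $|\partial_x^j\varphi|\le C\theta^j$ for $1\le j\le n$. Integration by parts gives $F_j^2\le F_{j-1}(F_{j+1}+CF_j)$, and so $F_j\le\eta F_n+C_\eta F_0$ for $j<n$. Now
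\[
\av{e^{-2\varphi}w\,\partial_x^{2j}w}=(-1)^j\av{(\partial_x-\varphi_x)^jf\;(\partial_x+\varphi_x)^jf},
\]
and $(\partial_x\pm\varphi_x)^jf$ differs from $\partial_x^jf$ by at most $C\sum_{i<j}\theta^{j-i}|\partial_x^if|$. Since $F_n^2=D_n$, we obtain
\begin{equation}\label{gard}
\av{e^{-2\varphi}w\LL w}+\|f_x-\varphi_xf\|^2+\|f_x\|^2\le-\tfrac12D_n+CF_0^2 .
\end{equation}
Because $f^2=\NN\rho$, the bounds (\ref{wd}) and (\ref{diss}) give
\[
F_0^2\le C(s^n+K^{-n})D_0\le C(s^n+K^{-n})D_n .
\]
Fix $s$ small. For large $K$ the right side of (\ref{gard}) is then at most $-D_n/4$.

\emph{Advection.} This term equals $\av{Vf(f_x-\varphi_xf)}$, which is at most $\av{V^2f^2}+\|f_x-\varphi_xf\|^2$. Let $m(x)=\int_x^{x+1}V^2$. On a unit interval $\sup f^2\le\int f^2+2\int|ff_x|$, and so
\begin{equation}\label{unit}
\int_x^{x+1}V^2f^2\le\int_x^{x+1}f_x^2+(m+m^2)\int_x^{x+1}f^2 .
\end{equation}
The last integral is at most $2\pi\NN R_0(x)$. Average over $x$, and use Young's inequality and (\ref{wc}). With $p=4+2/(ns)$,
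\begin{align*}
\av{V^2f^2}&\le\|f_x\|^2+\NN\av{R_0^{1+2ns}}+C\NN\big(1+\av{|V|^p}\big)\\
&\le\|f_x\|^2+2K^{-2n}D_0+C\NN\big(1+\av{|V|^p}\big).
\end{align*}
Combining this with (\ref{gard}) and (\ref{diss}) proves the claim for large $K$.
\end{proof}

\begin{proof}[Proof of the Theorem]
Let $z=w-Pw$. It solves (\ref{lin}) with the additional forcing $\LL Pw-(VPw)_x-Pw_t$. The function $\NN[z(t)]$ is locally Lipschitz for $t>t_0$. Being an infimum, its derivative is almost everywhere bounded by the derivative with the minimizing weight held fixed. Proposition \ref{coer} gives
\[
\dot\NN\le\big(-2c_1K^{2n}+C\av{|V|^p}\big)\NN+A\|z\|\big(\|Pw\|+\|Pw_t\|\big).
\]
It remains to remove $Pw_t$. The unweighted energy estimate gives
\begin{equation}\label{fwd}
\|w(t+\tau)\|\le A\|w(t)\|\qquad(0\le\tau\le2).
\end{equation}
Testing (\ref{lin}) and its time derivative against the finitely many low modes gives $\|Pw_{tt}\|\le A\|w\|$. By Taylor's formula, for $0<\eta\le1$,
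\[
\|Pw_t(t)\|\le\eta^{-1}\big(\|Pw(t)\|+\|Pw(t+\eta)\|\big)+A\eta\|w(t)\| .
\]
Choosing $\eta$ small, depending on $L$ and $K$, we arrive at
\[
\dot\NN\le\big(1-2c_1K^{2n}+C\av{|V|^p}\big)\NN+A\big(\|Pw(t)\|^2+\|Pw(t+\eta)\|^2\big).
\]
By Proposition \ref{mom} and its extension, the integral over $[t',t]$ of the coefficient of $\NN$ is at most $-c_1K^{2n}(t-t')+A$, provided $K\ge K_0$. \emph{This $K_0$ does not depend on $L$.}

Put $c_0=c_1/2$. Gronwall's inequality bounds $\|z(t)\|^2$ by the right side of (\ref{main}), with the integral extended to $t+1$. By (\ref{fwd}),
\[
\|w(t)\|^2\le A\int_{t-2}^{t-1}\big(\|z\|^2+\|Pw\|^2\big)dt',
\]
which gives (\ref{main}) for $t\ge t_0+2$. For earlier times (\ref{fwd}) suffices.
\end{proof}

\subsection{Lyapunov Spectrum and Number of Levels}

Fix any level $J$ with $\ell\le\ell_0$, and let $K=2\pi/(3\ell)$.

\emph{Exact closure.} For two trajectories on the attractor, with coefficients $a^{(1)}_{jk}$ and $a^{(2)}_{jk}$, let $t_0\to-\infty$ in (\ref{main}):
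\begin{equation}\label{slave}
\|v_1(t)-v_2(t)\|^2\le A\int_{-\infty}^te^{-2\gamma(t-t')}\sum_{j\le J}\sum_k\big|a^{(1)}_{jk}(t')-a^{(2)}_{jk}(t')\big|^2dt' .
\end{equation}
The whole field is thus a Lipschitz function of the past of the retained coefficients. Substituting it in $P_J(\LL v-vv_x)$ gives an exact closed equation for them, with memory fading at the rate $\gamma$. Such lifting maps underlie the determining forms of \cite{FJKT}. The new feature here is the resolution $\ell_0$, which is independent of $L$.

\emph{Entropy.} By (\ref{slave}), $P_J$ is injective on the compact space of complete trajectories. It is continuous and commutes with time shifts, so it is a conjugacy onto its image. The retained levels therefore have exactly the topological entropy of the attractor, and exactly the Kolmogorov-Sinai entropy of each invariant measure.

\emph{Lyapunov exponents.} For a tangent vector $w$ along any trajectory, let
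\[
\lambda(w)=\limsup_{t\to\infty}t^{-1}\log\|w(t)\|,\qquad
\lambda_J(w)=\limsup_{t\to\infty}t^{-1}\log\|P_Jw(t)\| .
\]
Inequality (\ref{main}) gives
\[
\lambda_J(w)\le\lambda(w)\le\max\{\lambda_J(w),-\gamma\}.
\]
The subspaces $\{\lambda\le a\}$ and $\{\lambda_J\le a\}$ hence coincide for all $a\ge-\gamma$. Discarding the fine coefficients leaves \emph{every exponent above $-\gamma$ unchanged, with its multiplicity}. For the Nikolaevskii model $\gamma$ is proportional to $\ell^{-6}$.

In particular the sum $\Sigma$ of the positive exponents is exact. The Lyapunov dimension is exact whenever the exponents above $-\gamma$ have a negative sum. In any case, replacing the remaining exponents by $-\gamma$ changes it by at most $\Sigma/\gamma$.

\emph{Determining modes.} If two solutions satisfy $\|P(v_1-v_2)\|\to0$, then $\|v_1-v_2\|\to0$ by (\ref{main}). At most $K_0L/\pi$ real Fourier modes, or $O(L)$ Meyer coefficients, are therefore determining.

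The order $L$ cannot be improved. Let $q_*$ be the upper edge of the unstable band. It equals $(1+\sqrt\epsilon)^{1/2}$ for the Nikolaevskii model with $\epsilon>0$, and $1$ for KS. Given $K<q_*$ and large $L$, there is an admissible wavenumber $q>\max(K,q_*/2)$ with $\sigma(q)>0$. Restrict the equation to odd functions of period $2\pi/q$. The origin is hyperbolic with one unstable direction, so it has index $-1$ for the time-one map. That map is compact and has a global attractor, so its total fixed point index is $1$ \cite{Nuss}. Hence there is a nonzero time-periodic or steady solution with $Pv\equiv0$, and the modes below $K$ are not determining.

The least number $N_{\rm det}$ of lowest Fourier modes that are determining thus satisfies
\[
\big(q_*/\pi-o(1)\big)L\le N_{\rm det}\le(K_0/\pi)L .
\]

\section{Conclusion}

For the Nikolaevskii model at each $\epsilon$, and for the KS equation, one resolution $\ell_0$ serves for all system sizes. The levels above this scale determine those below it, and carry the entropy and the upper part of the Lyapunov spectrum exactly. This holds however large the local amplitude occasionally becomes. What matters is the mean number of modes per unit length, because a spectral gap can be redistributed in space.

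The result has three limitations. First, it eliminates the fine levels exactly, with memory. It makes no claim that the Galerkin system obtained by setting them to zero has the same spectrum. Second, the prefactor $A$ depends on $L$, and we have not evaluated $K_0$, so the theorem does not certify the particular mesh of \cite{XGXT}.

Third, Lemma \ref{gap} needs a true spectral gap, which the compactly supported Daub4 basis of \cite{XGXT} does not provide. For that basis we obtain slightly less. The unweighted energy estimate and (\ref{unit}) give
\[
\tfrac d{dt}\|w\|^2\le-\|w_x\|^2+C\big[1+(L\av{|V|^p})^{4/p}\big]\|w\|^2,\qquad p\ge4.
\]
Combine this with $\|w-P_Jw\|\le C\ell\|w_x\|$ and Proposition \ref{mom}. It follows that $C_pL^{1+2/p}$ Daubechies coefficients are determining, for every $p\ge4$. Whether $O(L)$ of them suffice remains open.

\begin{thebibliography}{99}
\bibitem{WH} R. W. Wittenberg and P. Holmes, Chaos {\bf 9}, 452 (1999).
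\bibitem{Yang} H. Yang, K. A. Takeuchi, F. Ginelli, H. Chat\'e and G. Radons, Phys. Rev. Lett. {\bf 102}, 074102 (2009).
\bibitem{XTGT} H. Xi, R. Toral, J. D. Gunton and M. I. Tribelsky, Phys. Rev. E {\bf 62}, R17 (2000).
\bibitem{XGXT} G. Xiong, J. D. Gunton, H. Xi and R. Toral, arXiv:nlin/0105036 (2001).
\bibitem{FP} C. Foias and G. Prodi, Rend. Sem. Mat. Univ. Padova {\bf 39}, 1 (1967).
\bibitem{NST} B. Nicolaenko, B. Scheurer and R. Temam, Physica D {\bf 16}, 155 (1985).
\bibitem{JRT} M. S. Jolly, R. Rosa and R. Temam, Adv. Differential Equations {\bf 5}, 31 (2000).
\bibitem{FK} C. Foias and I. Kukavica, J. Dynam. Differential Equations {\bf 7}, 365 (1995).
\bibitem{Otto} F. Otto, J. Funct. Anal. {\bf 257}, 2188 (2009).
\bibitem{GJO} M. Goldman, M. Josien and F. Otto, arXiv:1503.06059 (2015).
\bibitem{IKX} B. Ingimarson, I. Kukavica and Q. Xu, arXiv:2611.04134 (2026).
\bibitem{LKQZ} Z. Li, Q. Ke, Z. Qiu and X.-Y. Zhang, arXiv:2612.32945 (2026).
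\bibitem{CD} A. Cheskidov and M. Dai, arXiv:1510.00379 (2015).
\bibitem{Good} J. Goodman, Comm. Pure Appl. Math. {\bf 47}, 293 (1994).
\bibitem{Witt} R. W. Wittenberg, Discrete Contin. Dyn. Syst. {\bf 34}, 5325 (2014).
\bibitem{Daub} I. Daubechies, {\it Ten Lectures on Wavelets} (SIAM, 1992).
\bibitem{DOW} C. De Lellis, F. Otto and M. Westdickenberg, Quart. Appl. Math. {\bf 62}, 687 (2004).
\bibitem{GO} L. Giacomelli and F. Otto, Comm. Pure Appl. Math. {\bf 58}, 297 (2005).
\bibitem{HJ} V. Havin and B. J\"oricke, {\it The Uncertainty Principle in Harmonic Analysis} (Springer, 1994).
\bibitem{GV} R. F. Gundy and N. Th. Varopoulos, C. R. Acad. Sci. Paris {\bf 289}, A13 (1979).
\bibitem{FJKT} C. Foias, M. S. Jolly, R. Kravchenko and E. S. Titi, J. Math. Phys. {\bf 53}, 115623 (2012).
\bibitem{Nuss} R. D. Nussbaum, Trans. Amer. Math. Soc. {\bf 171}, 349 (1972).
\end{thebibliography}

\end{document}
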